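# Eisenstein classes and the finiteness of Ш for CM elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be an elliptic curve with complex multiplication over an arbitrary number field $F$. We prove that if $L(E/F,1)\ne0$, then $E(F)$ and the whole Tate–Shafarevich group of $E/F$ are finite. The classical proofs use elliptic units and need $F(E_{\rm tors})$ to be abelian over the CM field. We use instead the topological Eisenstein class of Bergeron, Charollois and García, paired with divisors on the Fargues–Fontaine curve. This gives local zeta elements satisfying a reciprocity law and a class number formula at every prime, ordinary or supersingular.

# Introduction: group determinants and class number formulas

## Factoring a determinant

Dedekind noticed that for a finite abelian group $G$,
$$\det(X_{gh^{-1}})=\prod_\chi\sum_g\chi(g)X_g .$$
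If $G=\mathrm{Gal}(L/F)$, the regulator of $L$ factors in the same way, and so does $\zeta_L$. The class number formula equates the two products. It cannot match their factors, which are only numbers.

Now choose auxiliary primes $q$ split in $L$, and homomorphisms $\lambda_q=y_q\,\mathrm{ord}_q+x_q\log_q$ on $F_q^\times$, where $\log_q$ is a discrete logarithm. Differentiate the $L$-values in the directions $\lambda_q$, and add the corresponding rows to the regulator. All the factors become polynomials in the $(x_q,y_q)$.

**Observation.** *For well-chosen primes, the factors of the regulator are irreducible and distinct. A class number formula that holds as an identity of polynomials therefore matches the factors one by one, up to a permutation.*

## A theorem and some questions

**Theorem A.** *Let $E$ be an elliptic curve over a number field $F$, with complex multiplication over $\overline F$. If $L(E/F,1)\neq0$, then $E(F)$ and $Ш(E/F)$ are finite.*

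Let $K$ be imaginary quadratic and $F/K$ any finite extension. A Hecke character $\psi$ of $F$ has *weight* $k$ if $\psi((\alpha))=N_{F/K}(\alpha)^k$ for $\alpha\equiv1$ modulo its conductor. We call it *critical* if $k\ge1$ and $k\ne2$; weight 2 is left out to avoid exceptional local factors. An embedding $\overline{\mathbf Q}\subset\mathbf C_p$ turns $\psi$ into a character of $G_F$ sending the arithmetic Frobenius at $v$ to $\psi(v)$.

**Theorem B.** *Let $\psi$ be critical, with $L(\psi^{-1},0)\ne0$. The Bloch–Kato Selmer group $H^1_f(F,\psi\otimes\mathbf Q_p/\mathbf Z_p)$ is finite for every $p$ and every embedding. It is zero for all but finitely many $p$.*

The main difficulty lies at the primes that do not split in $K$. Three questions remain: the exact Birch–Swinnerton-Dyer formula, the converse of Theorem B, and CM types not induced from an imaginary quadratic field.

## Relation with the work of Rubin and of Kings–Sprang

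When $F(E_{\rm tors})/K$ is abelian, Theorem A is due to Coates–Wiles [CW], Arthaud [Ar] and Rubin [Ru], and Burungale–Flach [BF] prove the exact formula. Heegner points treat curves over totally real fields. Hsieh's Eisenstein congruences [Hs] bound Selmer groups over CM fields from below, at ordinary primes.

For general $F$, the critical values were studied by Colmez [Co2], Bergeron–Charollois–García [BCG2] and Kings–Sprang [KS]. No Euler system is known for them.

Our starting point is the class $E[D]$ of [BCG, Ch. 1]. The classes at auxiliary primes are those of Dasgupta–Spieß [DS]. Proposition 1.2 is modelled on Colmez's residue formula [Co1] and on Gross's refined class number formula [Gr]. The use of divisors follows Fargues [Fa], and is close to Li-Huerta's work [LH] on the plectic conjecture of Nekovář and Scholl. We select primes as Mazur–Rubin do [MR], and take limits of primes as Sweeting does [Sw].

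# Chapter 1. Construction of zeta elements: topological aspects

## 1.1. Summary

Fix $\overline{\mathbf Q}\subset\mathbf C$ and $\overline{\mathbf Q}\subset\mathbf C_p$. Put $d=[F:K]$ and $\Sigma=\mathrm{Hom}_K(F,\overline{\mathbf Q})$. Let $\Sigma_v\subset\Sigma$ consist of the embeddings inducing $v$ through $\mathbf C_p$, and put $e_v=|\Sigma_v|$. For $v\mid p$, this is $0$ or $[F_v:\mathbf Q_p]$ if $p$ splits in $K$, and $\frac12[F_v:\mathbf Q_p]$ otherwise.

Let $\mathcal O$ be the ring of integers of a finite extension of $\mathbf Q_p$, enlarged when needed, and $\varepsilon$ the cyclotomic character. Characters of $G_{F_v}$ are viewed on $F_v^\times$, with uniformizers corresponding to arithmetic Frobenius.

To a character $\Phi:G_F\to R^\times$, with $R$ a finite local $\mathcal O$-algebra, we attach antisymmetric multilinear forms $Z$ in $e_v$ classes of $H^1(F_v,\Phi)$ for each $v\mid p$. Over the torsion-free rings to which we later pass, they are linear forms on
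$$N(\Phi)=\bigotimes_{v\mid p}\bigwedge^{e_v}H^1(F_v,\Phi).$$
We use pro-étale cohomology of diamonds over $\mathbf C_p$. By $R\Gamma_c$ we mean the colimit of cohomology with quasi-compact closed supports.

## 1.2. The Eisenstein class

Let $A/\overline{\mathbf Q}$ be the abelian variety with $A(\mathbf C)=\mathbf C^\Sigma/\mathcal O_F$. Fix an odd prime $c\ne p$ at which all our characters are unramified, and put $D=A[c]-c^{2d}[0]$.

Let $S'$ be a finite set of primes not dividing $c$, containing those above $p$ and generating the ray class group modulo $c$. The group $\Gamma$ of $S'$-units congruent to 1 modulo $c$ is free of rank $d+|S'|-1$.

Let $\widetilde A$ be the inverse limit of $A_{\mathbf C_p}$ under the integral $S'$-units. Multiplication by $p$ kills higher cohomology modulo $p$, so $R\Gamma(\widetilde A,R)=R$. By Scholze's primitive comparison theorem [Sc], the analogous statement is true for $\widehat{\mathscr O}$ and almost true for $\mathscr O^+/p^n$.

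For $v\in S'$, let $M_v$ be the generic fibre of the universal cover of $A[v^\infty]$. It is an $F_v$-vector space, equal to $F_v$ if $e_v=0$. The product $\mathcal T=\prod M_v$ is open in $\widetilde A$ and meets $A[c]$ only at $0$. Extension by zero, followed by summation against the degree zero cycle $D$, gives an equivariant map
$$\mathrm{Eis}:R\Gamma_c(\mathcal T\smallsetminus0,R)\longrightarrow\mathrm{fib}\big(R\Gamma(\widetilde A,R)\to R^{A[c]}\big)=(R^{A[c]}/R)[-1]\longrightarrow R[-1].$$
This is the class $E[D]$ in dual form. Its composite with the boundary map at the origin is multiplication by $\pm(1-c^{2d})$.

## 1.3. Local classes

Let $\delta_v\in H^1(F_v^\times,R\Gamma_c(M_v\smallsetminus0,\mathbf Z))$ be the boundary of the class $1$ at the origin.

Suppose $e=e_v>0$. We use the following facts from [SW], [Fa, §2] and [FS, II.3.6].

- $M_v$ is the space of sections of $\mathscr O(e)$ on the Fargues–Fontaine curve of $F_v$. The coordinates $\log_\sigma$ of its logarithm are the evaluations at the points $\sigma\in\Sigma_v$.
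- $(M_v\smallsetminus0)/F_v^\times$ is the space $\mathrm{Div}^e$ of divisors of degree $e$.
- $\mathrm{Div}^1=\mathrm{Spd}\,\breve F_v/\mathrm{Frob}$, and its $F_v^\times$-torsor is the Lubin–Tate torsor.
- The sum map $\pi:(\mathrm{Div}^1)^e\to\mathrm{Div}^e$ is quasi-compact and quasi-pro-étale, and is the quotient by $\mathfrak S_e$.

So $\Phi_v$ defines a local system on $\mathrm{Div}^e$, with pullback $\Phi_v^{\boxtimes e}$. Its sections are the functions with $f(at)=\Phi_v(a)f(t)$. The map $\pi$ has no higher direct images, and summing over $\mathfrak S_e$ defines a trace. For $\alpha_i\in H^1(F_v,\Phi)$ put
$$\rho_v=\mathrm{Tr}(\alpha_1\boxtimes\dots\boxtimes\alpha_e)\in H^e(\mathrm{Div}^e,\Phi_v).$$
If $e_v=0$, let $\rho_v$ be the function $\Phi_v$ on $F_v^\times$. In both cases set
$$z_v=\delta_v\cup\rho_v\in H^{e_v+1}\big(F_v^\times,R\Gamma_c(M_v\smallsetminus0)\otimes\Phi_v\big).$$

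For $v\nmid p$ we need two further classes in $H^1(F_v^\times,C_c^\infty(F_v)\otimes\Phi_v)$.

- If $\Phi_v$ is unramified, $u_v$ is trivial on units and sends a uniformizer to $1_{\mathcal O_v}$.
- If $\Phi_v=1$ and $\lambda:F_v^\times\to R$ is a homomorphism, $z_\lambda$ is the cocycle $a\mapsto(1-a)(\lambda1_{\mathcal O_v})$. Its value at the origin is $\lambda$, and $z_{\rm ord}=u_v$.

## 1.4. Two formulas

Let $S$ contain the primes above $p$ and those ramified in $\Phi$. Let $Q$ consist of $r$ further primes with $\Phi_q=1$, each with a homomorphism $\lambda_q$. Complete $S\cup Q$ to a set $S'$, and define
$$Z^S_{Q,\lambda}=\Big\langle\mathrm{Eis}\Big(\bigcup_{v\in S}z_v\cup\bigcup_{q\in Q}z_{\lambda_q}\cup\bigcup_{\text{other }v}u_v\Big),[\Gamma]\Big\rangle\in R .$$
This makes sense because $\prod_{v\in S'}\Phi_v$ is trivial on $\Gamma$. By Shapiro's lemma it is independent of $S'$, with compatible orientations. In particular, taking $\lambda_q=\mathrm{ord}_q$ amounts to deleting $q$. We write $Z^S$ when $Q$ is empty.

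**Proposition 1.1.** *Adding an unramified prime $v$ to $S$ multiplies $Z$ by $1-\Phi(v)^{-1}$. Let $\nu=(1+X)^\lambda$ be a character with values in $R[X]/X^{r+1}$, locally trivial on $S$ and unramified outside $Q\cup\{q'\}$. Then*
$$Z^{S\cup Q\cup\{q'\}}(\Phi\nu)=\big(1-\Phi(q')^{-1}\big)\,Z^S_{Q,\lambda}(\Phi)\,X^r .$$

*Proof.* If $v\nmid p$, then $z_v$ is the cocycle $a\mapsto(1-a)(\Phi_v1_{\mathcal O_v})$. For unramified $\Phi_v$ it sends a uniformizer to $1_{\mathcal O_v^\times}$, so it equals $(1-\Phi(v)^{-1})u_v$. At $q\in Q$, subtract the coboundary of $1_{\mathcal O_q}$. What remains is $X$ times a cochain congruent to $z_{\lambda_q}$ modulo $X$. ∎

**Proposition 1.2** (class number formula). *Let $R=(\mathcal O/p^n)[t]/t^{|S|+1}$ and $\Phi\equiv1+t\xi \bmod t^2$. Suppose the classes $\alpha_{v,i}$ reduce modulo $t$ to homomorphisms $\lambda_{v,i}$ that lift to $\mathcal O$. Fix $v_0\in S$. Up to an error killed by an integer depending only on $F$,*
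$$Z^S_{Q,\lambda}\equiv\pm(1-c^{2d})\,t^{|S|-1}\det\big(\lambda_{v,i};\ \xi_v\ (v\in S\smallsetminus v_0);\ \lambda_q;\ \mathrm{ord}_v\ (\text{other }v)\big)\big|_\Gamma \mod t^{|S|}.$$

*Proof.* Put $\lambda_v=\lambda_{v,1}\cup\dots\cup\lambda_{v,e}$, a class of the group $F_v^\times$. Its pullback to $(\mathrm{Div}^1)^e$ is $\prod_i\sum_j\mathrm{pr}_j^*\lambda_{v,i}$. This is the sum of the $\mathfrak S_e$-translates of $\boxtimes_i\lambda_{v,i}$, plus terms killed by the order of $H^2(F_v,\mathbf Z_p)$. Taking traces, $\rho_v\equiv\lambda_v$ modulo $t$, up to an error of the permitted kind, which we suppress. So modulo $t$, the class $z_v$ is the boundary of $\lambda_v$ at the origin.

Represent $z_v$ by a pair of cochains $(\alpha,\beta)$, with $\alpha$ valued in $R\Gamma_c(M_v)$ and $\alpha(0)=d\beta$. We may take $\alpha=t\alpha'$ and $\beta\equiv\lambda_v$. Then $\alpha'(0)=d\beta/t$ represents $\pm\xi_v\cup\lambda_v$ modulo $t$.

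Use $t\alpha'$ in place of $z_v$ for each $v\ne v_0$, and extract $t^{|S|-1}$. Modulo $t$, the remaining product is the boundary at the origin of the cup product of all the listed homomorphisms. Apply $\mathrm{Eis}$ and evaluate on $[\Gamma]$. ∎

The rows $\mathrm{ord}_v$ turn this determinant into a bounded index times the determinant of the other rows on the $(S\cup Q)$-units.

# Chapter 2. Auxiliary primes and statement of the main results

## 2.1. Sequences of primes

Let $R$ now be a complete noetherian local $\mathcal O$-algebra with finite residue field. We take limits along a non-principal ultrafilter. We allow $S$ and $\Phi$ to depend on the index $i$, with $\Phi_i$ defined modulo $\mathfrak m^{n_i}$ and $n_i\to\infty$. The residual character and the local characters at $p$ are fixed, and $|S_i|$ is bounded.

An *auxiliary prime* is a sequence $q=(q_i)$ with $\Phi_i(q_i)\to1$ and $Nq_i\to1$ $p$-adically. A *datum* $(Q,\lambda)$ is a finite set of distinct auxiliary primes together with forms $\lambda_q=y_q\mathrm{ord}_q+x_q\log_q$. By compactness we obtain limits $Z_{Q,\lambda}$, multilinear in the $\lambda_q$.

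Perfect complexes of bounded size converge too, as do maps between them and the Poitou–Tate triangles. Cohomology in this setting means that of the limit complexes.

Put $\mathfrak K=F(\mu_{p^\infty},(F^\times)^{1/p^\infty})$.

**Lemma 2.1.** *Given finitely many $\lambda_v:F_v^\times\to\mathbf Z/p^n$, there is a character $G_F\to\mathbf Z/p^n$ with local components $2\lambda_v$, ramified at exactly one further prime $q'$, and totally ramified there. The only condition on $q'$ is a Frobenius condition in a finite subextension of $\mathfrak K$.*

*Proof.* Let $B\subset F^\times/p^n$ be the finite group of classes with valuations divisible by $p^n$ away from the given places. By class field theory, we need $Nq'\equiv1 \bmod p^n$ and the power residue symbol at $q'$ to equal $-2\sum\lambda_v$ on $B$. The kernel of $B\to F(\mu_{p^n})^\times/p^n$ is killed by 2. So Kummer theory and Chebotarev's theorem provide $q'$. ∎

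We may require auxiliary primes to split in larger and larger finite parts of Galois extensions $\mathcal N_i/F$. These contain $\mu_{p^\infty}$ and the field cut out by $\Phi_i$. They will always be abelian over a fixed finite Galois extension $L/F$ contained in them.

**Lemma 2.2.** *Let $\mathcal K$ be a residue field of $R[1/p]$. Let $\Phi_1,\dots,\Phi_m$ be characters of $\mathrm{Gal}(\mathcal N/L)$, distinct in $\mathcal K$. Evaluation at the Frobenius of a prime above $q$ is a linear form on $\bigoplus H^1(L,\Phi_j)\otimes\mathcal K$. As $q$ varies, these forms are Zariski dense among those vanishing on the classes that die on $\mathcal N$. If $\Phi_j\ne1$, no nonzero class of $H^1(L,\Phi_j)\otimes\mathcal K$ dies.*

*Proof.* By Chebotarev's theorem the forms are the evaluations at sequences in $G_{\mathcal N_i}$. They form an additive group, so their Zariski closure is their span. The span is stable under the operators $(\Phi_j(g))_j$, hence is a product over $j$. A class that dies on $\mathcal N$ is killed by all $\Phi_j(g)-1$, because $\mathcal N/L$ is abelian. ∎

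## 2.2. Determinants

Let $\mathsf D$ be the fibre of the map
$$R\Gamma(\mathcal O_{F,S},\varepsilon\Phi^{-1})\to\bigoplus_{v\mid c}R\Gamma(\mathcal O_F/v,\varepsilon\Phi^{-1}).$$
It is represented by free modules $\mathsf D^1\to\mathsf D^2$ whose ranks differ by $d$. Fix bases. Allow ramification at $Q$, and take the fibre of the local invariants at $Q$. This gives a complex $\mathsf D^1\oplus R^Q\to\mathsf D^2$, where the new coordinates are the $\mathrm{ord}_q$.

By local duality, a class in $H^1(F_p,\Phi)=\bigoplus_{v\mid p}H^1(F_v,\Phi)$ defines a linear form on $\mathsf D^1\oplus R^Q$, up to the differential. So does each $\lambda_q$. Thus $\omega=\alpha_1\wedge\dots\wedge\alpha_d$ and a datum give a square matrix
$$\mathsf M:\mathsf D^1\oplus R^Q\to\mathsf D^2\oplus R^d\oplus R^Q,\qquad \eta_{Q,\lambda}(\omega):=\det\mathsf M .$$
We write $\eta_\emptyset$ and $Z_\emptyset$ for the empty datum. Again $\lambda_q=\mathrm{ord}_q$ amounts to deleting $q$. Adding $v$ to $S$ multiplies $\eta$ by $1-\Phi(v)^{-1}$ and by a unit independent of the datum.

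Call $\mathcal K$ *regular* if the following hold in $\mathcal K$:

- $\Phi_v\ne1,\varepsilon$ for $v\in S$, and $\Phi(v)\ne Nv$ for $v\mid c$;
- the characters $1,\Phi,\varepsilon\Phi^{-1}$ are distinct on $G_L$.

Suppose this holds, and that $\omega$ and the $\lambda_q$ are nonzero. Then $\ker\mathsf M$ lies in $H^1(F,\varepsilon\Phi^{-1})$. By Poitou–Tate duality, $\mathrm{coker}\,\mathsf M$ is dual to the Selmer group of $\Phi$ with local conditions $\langle\alpha_i\rangle$ at $p$ and $\langle\lambda_q\rangle$ at $Q$. Adding one auxiliary prime replaces $\mathsf M$ by
$$\begin{pmatrix}\mathsf M&a\\ xb&y+x\mathsf s\end{pmatrix}.\tag{2.1}$$
Up to sign, $a$ and $b$ are the evaluations at Frobenius on classes of $\Phi$ and of $\varepsilon\Phi^{-1}$. We have no control over $\mathsf s$.

**Lemma 2.3.** *Let $\mathcal K$ be regular.*

*(a) For decomposable $\omega\ne0$ over $\mathcal K$, every $Q$ can be enlarged so that $\eta_{Q,\lambda}(\omega)$ is not identically zero.*

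*(b) Suppose $L/F$ is abelian (possibly trivial) and $\mathcal K$ is regular for all $\chi\Phi$, with $\chi$ a character of $\mathrm{Gal}(L/F)$. Then the tensors $\bigotimes_\chi\eta_{Q,\lambda}(\chi\Phi)$ span $\bigotimes_\chi\big(\bigwedge^dH^1(F_p,\chi\Phi)\otimes\mathcal K\big)^*$.*

*Proof.* (a) If $\mathsf M$ is singular, choose $q$ with $a\ne0$ in its cokernel and $b\ne0$ on its kernel. With $(x,y)=(1,0)$, the corank drops by one, whatever $\mathsf s$ is.

(b) By (a), some tensor is nonzero. Take any such tensor. Each factor $\eta_\chi$ generates $\bigwedge^dY_\chi$, where $Y_\chi\subset H^1(F_p,\chi\Phi)^*$ is the image of the global classes killed by the $\lambda_q$.

By (2.1), a new prime replaces $\eta_\chi$ by $(y+x\mathsf s_\chi\pm x\,a_\chi\otimes b_\chi)\eta_\chi$, with $a_\chi\otimes b_\chi$ acting as a derivation. By Lemma 2.2, the elements $a_\chi\in H^1(F_p,\chi\Phi)^*/Y_\chi$ and $b_\chi\in Y_\chi^*$ are jointly Zariski dense. Taking the term linear in $x$, we see that the span is stable under $\bigoplus_\chi\mathfrak{gl}(H^1(F_p,\chi\Phi)^*)$. This Lie algebra acts irreducibly. ∎

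## 2.3. The weight curve

Let $K_{\mathfrak p}$ be the closure of $K$ in $\mathbf C_p$. Let $\varphi:G_K\to\mathcal O_{\mathfrak p}$ be a nonzero multiple of the logarithm of a Hecke character of weight one. It has open image, is unramified outside $p$, and is nonzero on every decomposition group.

It is also nonzero on $G_{\mathfrak K}$, since every $\mathbf Z_p$-extension of $F$ inside $\mathfrak K$ is cyclotomic. So in Lemma 2.1 **we always choose $q'$ with $\varphi(q')$ bounded away from zero**.

Put $\Lambda=\mathcal O[[\mathcal O_{\mathfrak p}]]$, with tautological character $[\varphi]:G_K\to\Lambda^\times$. Let $\mathfrak X$ be the space of locally $K_{\mathfrak p}$-analytic characters of $\mathcal O_{\mathfrak p}$. Over $\mathbf C_p$ it is an open disc [ST, Thm. 3.6]. It contains all characters of finite order, so $\Lambda$ embeds in its field $\mathbb F$ of meromorphic functions.

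Every critical character is $\chi\cdot(s\circ\varphi)$, with $\chi$ of finite order and $s\in\mathfrak X$. We call such points $s$ critical. Points of weight $k\ge3$ accumulate at the trivial character $\mathbb 1$.

**Lemma 2.4.** *For $v\mid p$, the sheaf on $\mathfrak X$ defined by $H^1(F_v,\chi[\varphi])$ has a saturated subsheaf $W_v$ of rank $e_v$ with the following properties.*

*(a) Its fibre at a critical point is $H^1_f$.*

*(b) If $\chi_v=1$, its image in $\mathrm{Hom}(F_v^\times,\mathbf C_p)$ at $\mathbb 1$ has dimension $e_v+1$ and contains $\varphi_v$. If also $e_v<[F_v:\mathbf Q_p]$, it does not contain $\log\varepsilon$.*

*Proof.* If $p$ splits, take everything when $e_v>0$, and the torsion subsheaf when $e_v=0$.

Otherwise, let $\tau\notin\Sigma_v$ be an embedding of $F_v$. A character of weight one has Hodge–Tate weight zero at $\tau$, so $\varphi$ is a coboundary in $\mathbf C_p\otimes_{F_v,\tau}\mathcal O[1/p]$. On an open subgroup it is the coboundary of an arbitrarily small element. Exponentiating trivializes the family $\mathbf C_p\otimes_\tau\chi(s\circ\varphi)$ there, over any given affinoid of $\mathfrak X$. By Tate [Ta], its $H^1$ over $F_v$ is a line bundle, compatible with specialization. For the trivial character the fibre is generated by $\log\varepsilon$.

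Let $W_v$ be the kernel of the map to the sum of these line bundles. At a critical point this map has kernel $H^1_g$, by [BK, Lemma 3.8.1] and Tate's theorem. Since the weight is not 2, we have $H^1_g=H^1_f=H^1_e$, of dimension $e_v$. So the map is onto there, which gives (a).

For (b), note that $H^2$ vanishes near $\mathbb 1$, so $H^1$ commutes with specialization. Its torsion is one-dimensional and reduces to the line through $\varphi_v$. ∎

These sheaves are compatible with Shapiro's lemma, since this is true at critical points. We write $\ell(s)$ for a local generator of $\bigotimes_v\bigwedge^{e_v}W_v$ modulo torsion.

## 2.4. Statements

**Theorem 2.5** (reciprocity law). *Let $\psi$ be critical and let $\ell$ generate $\bigotimes_v\bigwedge^{e_v}H^1_f(F_v,\psi)$. There is $\kappa\ne0$ such that*
$$Z^S(\psi\nu)(\ell)=\kappa\,L_S((\psi\nu)^{-1},0)$$
*for every $S$ and every $\nu$ of finite order, unramified outside $S$ and locally trivial above $pc$.*

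**Theorem 2.6** (determinant formula). *Let $\Phi=\chi[\varphi]$, with $\chi$ of finite order. There is a sequence of finite abelian extensions of $F$ such that, for all data split in them and all $s\in\mathfrak X$,*
$$Z_{Q,\lambda}(\ell(s))\;\eta_\emptyset(\ell(s))=Z_\emptyset(\ell(s))\;\eta_{Q,\lambda}(\ell(s)).$$

Chapter 3 proves the first theorem. Chapter 4 treats the second at points of finite order, which is enough when $p$ splits. Otherwise $\ell(s)$ is not an Iwasawa function, and Chapters 5 and 6 carry the identity to the whole curve.

# Chapter 3. Evaluation on critical characters

## 3.1. The local computation

Let $\psi$ have weight $k$. The common zero set of the $\log_\sigma$ in $M_v$ is the rational Tate module $F_vt_v$. The function
$$f_v(at_v)=\psi_v(a)\prod_{\sigma\in\Sigma_v}\sigma(a)^k$$
is locally constant on $F_v^\times t_v$. The polar part $f_v\prod_\sigma\log_\sigma^{-k}$ is invariant, so it defines a class in $H^{e_v}(\mathrm{Div}^{e_v},\psi\otimes\widehat{\mathscr O})$.

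**Lemma 3.1.** *The image of $\rho_v(\ell_v)$ is a nonzero multiple of this class.*

*Proof.* We may assume $e_v>0$. Take the basis $\alpha_\sigma=\exp(a_\sigma)$ of $H^1_f$, where $a_\sigma\ne0$ lies in the $\sigma$-component of $D_{\rm dR}(\psi)$.

Over $\mathrm{Div}^1$, the fundamental exact sequence describes $\alpha_\sigma$ as a torsor. Its points are the sections of $\psi\otimes\mathscr O$ on the Fargues–Fontaine curve with polar part $a_\sigma$, of order $k$, along the moving divisor. Evaluate these sections at the fixed point of the curve given by $\mathbf C_p$. The values lie in $\psi\otimes\log_\sigma^{-k}\widehat{\mathscr O}$ and have a common nonzero polar part. Hence $\alpha_\sigma\otimes1$ is the boundary of a nonzero section of
$$\mathcal P_\sigma=\psi\otimes\big(\log_\sigma^{-k}\widehat{\mathscr O}/\widehat{\mathscr O}\big).$$

The exterior product of these classes is supported at the point $(\sigma)_{\sigma\in\Sigma_v}$ of $(\mathrm{Div}^1)^{e_v}$. Its coordinates are distinct, so $\pi$ is an isomorphism near it. There $\log_\sigma$ pulls back to a unit times the logarithm on the $\sigma$-th factor. So both classes in the lemma come from nonzero sections of $\boxtimes_\sigma\mathcal P_\sigma$.

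Such sections are unique up to a scalar. Indeed, let $F_{v,\infty}$ be the completed Lubin–Tate tower. On the Lubin–Tate cover, $\mathcal P_\sigma$ has graded pieces
$$\psi\otimes(F_{v,\infty}\widehat\otimes_{F_v,\sigma}\mathbf C_p)\log_\sigma^{-j},\qquad1\le j\le k.$$
By Tate's theorem, the $\mathcal O_v^\times$-invariants of this piece vanish for $j\ne k$ and form a line for $j=k$. Apply this to each factor in turn. ∎

## 3.2. Proof of Theorem 2.5

By Lemma 3.1, we may replace $z_v$ by the cocycle sending a uniformizer to the restriction of the polar part to one orbit of $\mathcal O_v^\times$. Put $\Gamma_0=\Gamma\cap\mathcal O_F^\times$. Then $Z^S$ becomes a sum, over ray classes modulo $c$, of numbers $\langle\mathrm{Eis}(h),[\Gamma_0]\rangle$. Each $h$ is a $\Gamma_0$-invariant polar part at finitely many torsion points of an abelian variety $A'$ isogenous to $A$.

On such classes, $\mathrm{Eis}$ is given by a $\Gamma_0$-equivariant map
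$$\mathrm{fib}\big(R\Gamma(A',\mathscr O)\to\mathbf C_p^{A'[c]}\big)\to\mathbf C_p[-1]$$
which extends summation against $D$ and is compatible with $[p]^*$. There is only one such map. The difference of two lies in $\bigoplus_{i\ge1}H^{i-1}(\Gamma_0,H^i(A',\mathscr O)^*)$, where $[p]^*$ acts by $p^i$.

The map is therefore defined over $\overline{\mathbf Q}$, and we compute it over $\mathbf C$. By Serre duality, it is an equivariant class in $H^{d-1}(A'\smallsetminus A'[c],\Omega^d)$ with residue $D$. This is the scalar part of the class of [KS], and we recall the calculation. On $\mathbf R_{>0}^\Sigma\times\mathbf C^\Sigma$ consider the closed, $(\mathbf C^\times)^\Sigma$-invariant Dolbeault Thom form
$$\bigwedge_\sigma\frac1{2\pi i}\,e^{-r_\sigma|z_\sigma|^2}(r_\sigma d\bar z_\sigma+\bar z_\sigma dr_\sigma)\wedge dz_\sigma .$$
Sum its translates over the preimage of $D$, with multiplicities, and integrate along the rays of $\mathbf R_{>0}^\Sigma$. The integral converges at infinity away from $A'[c]$. It converges at zero by Poisson summation, since $\deg D=0$. The result has residue $\pm D$ and is invariant under the trace of $[p]$, so it represents our class.

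To pair with $h$, take the component free of the $d\bar z_\sigma$ and differentiate it $k-1$ times in each $z_\sigma$. This gives
$$\pm\prod_\sigma\bar z_\sigma^kr_\sigma^{k-1}e^{-r_\sigma|z_\sigma|^2}dr_\sigma .$$
Its sum over the lattice, integrated over $\mathbf R_{>0}^\Sigma/\Gamma_0$, is Hecke's integral for a partial $L$-function at $0$.

Summing over ray classes gives $(\psi((c))-c^{2d})\,L_S((\psi\nu)^{-1},0)$, times a nonzero constant independent of $S$ and $\nu$. Finally $|\psi((c))|=c^{dk}\ne c^{2d}$. ∎

## 3.3. Consequences

Take a datum with $\lambda_q\in\mathbf Z_p\mathrm{ord}_q+\mathbf Z_p\log_q$. Lemma 2.1 globalizes $2\lambda$, trivially at $S$ and $c$, to characters with values in $\mathbf Z/p^n$. Consider the elements
$$\sum_\nu L_{S\cup Q\cup\{q'\}}((\psi\nu)^{-1},0)\,e_\nu\in\mathbf C_p[\mathbf Z/p^n],$$
where the $e_\nu$ are the idempotents. By Theorem 2.5 and Proposition 1.1, they converge to a series $\Theta(X)$ with
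$$\kappa\,\Theta(X)=2^r\big(1-\psi(q')^{-1}\big)Z_{Q,\lambda}(\ell)\,X^r+O(X^{r+1}).\tag{3.1}$$
Here $\psi(q')\ne1$, because $\varphi(q')\ne0$. The same formula holds, with another constant $\kappa$, if the polar parts of §3.1 are used in place of $\ell$.

**Corollary 3.2** (Artin formalism). *Suppose $\bigoplus_j\mathrm{Ind}_{F_j}^F\chi_j\simeq\bigoplus_j\mathrm{Ind}_{F'_j}^F\chi'_j$, with characters of finite order. There is $\kappa\in\mathbb F^\times$ such that*
$$\prod_jZ_{Q,\lambda}(\chi_j[\varphi])(\ell)=\kappa\prod_jZ_{Q,\lambda}(\chi'_j[\varphi])(\ell)$$
*for all data over $F$ that split in the fields cut out by these representations. A datum is transferred to an extension by taking all primes above $Q$.*

*Proof.* At points of weight $k\ge3$ the $L$-values are nonzero, and the identity follows from (3.1) and the Artin formalism for complex $L$-functions. These points accumulate in the connected curve $\mathfrak X$. ∎

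**Corollary 3.3.** *Let $\psi$ be critical with $L(\psi^{-1},0)\ne0$. For almost all $p$, and for a suitable $S$, the ratio $Z_{Q,\lambda}(\ell)/Z_\emptyset(\ell)$ is integral for all data as above.*

*Proof.* Let $S$ consist of the primes above $p$ and a fixed nonempty set containing the ramified primes. The Euler factors at $p$ cancel in the ratio. So the relevant partial $L$-values are computed, as in §3.2, at nonzero torsion points of order prime to $pc$. They are computed on finitely many fixed abelian varieties, one for each ray class.

The corresponding classes spread out over $\overline{\mathbf Z}[1/m]$ for some $m$, and these torsion points stay disjoint from the $c$-torsion modulo $p$. Hence $\Theta(X)/L_S(\psi^{-1},0)$ is integral for almost all $p$.

For large $p$, inertia above $p$ shows that the reduction of $\psi$ is nontrivial on $G_{F(\mu_p)}$, hence on $G_{\mathfrak K}$. So we can choose $q'$ with $1-\psi(q')^{-1}$ a unit. Apply (3.1). ∎

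# Chapter 4. Characters of finite order

Let $t$ be a parameter on $\mathfrak X$ at $\mathbb 1$. Write $Z_\chi(s)=Z_{Q,\lambda}(\chi[\varphi])(\ell(s))$.

**Proposition 4.1.** *Suppose $\chi_v\ne1$ for all $v\in S$. There are $a\ge0$ and $u\ne0$ such that, for all data,*
$$Z_\chi(s)=t^a\big(u\,\eta_{Q,\lambda}(\ell(\mathbb 1))+O(t)\big).$$

## 4.1. Regulators

Let $L/F$ be Galois with group $G$, and let $Q$ split in $L$. Let $\mathcal U$ be the space of $(S\cup Q)$-units of $L$, tensored with $\mathbf C_p$. Put
$$\mathcal W=\bigoplus_{w\mid S}W_w\oplus\bigoplus_{\mathfrak q\mid Q}\mathbf C_p\lambda_q .$$
Here $W_w$ is the space of Lemma 2.4(b) if $w\mid p$, and is $\mathbf C_p\varphi_w$ otherwise. The vector $\varphi\in\mathcal W$ annihilates $\mathcal U$. By Dirichlet's theorem and the normal basis theorem, the source and target of
$$\mathcal W/\varphi\to\mathcal U^*\tag{4.1}$$
are isomorphic $G$-modules.

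For a representation $\rho$ of $G$, let $P_\rho(\lambda)$ be the determinant of (4.1) on $(\,\cdot\otimes\rho)^G$. Up to constants, these polynomials are multiplicative in $\rho$ and invariant under induction. For a character $\chi$, the polynomial $P_\chi$ is multilinear. It is proportional to $\eta_{Q,\lambda}(\ell(\mathbb 1))$ if $\chi_v\ne1$ for all $v\in S$.

**Lemma 4.2.** *Every $Q$ can be enlarged so that all $P_\rho$ are nonzero, and the $P_\chi$, for $\chi$ of degree one, are irreducible and pairwise non-proportional.*

*Proof.* Fix nonzero forms $\lambda_q$. The kernel of (4.1) consists of the global additive characters of $L$ with local components in $\mathcal W$, modulo $\varphi$. The additive characters that vanish on all auxiliary Frobenius elements are spanned by $\varphi$ and $\log\varepsilon$. The latter is excluded by Lemma 2.4(b). So, by Lemma 2.2, the evaluations $(a,b)$ at a new prime are Zariski dense on the kernel and on the dual of the cokernel.

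Give the new prime the form $\mathrm{ord}+x\log$. To first order in $x$, the Schur complement in the block version of (2.1) perturbs (4.1) by the pairing
$$(\alpha,u)\mapsto\pm x\sum_{g\in G}a(g\alpha)b(gu).$$
The kernel and cokernel are isomorphic $G$-modules. So for generic $(a,b)$ this pairing is nonzero between the kernel and the dual of the cokernel, and the corank drops for generic $x$. Iterating, we make (4.1) bijective at some $\lambda^0$, with $Q$ nonempty.

Add one more prime $q$. For an old prime $q_1$, vary only $\lambda_{q_1}=\lambda^0_{q_1}+x_1\lambda^1_{q_1}$ and $\lambda_q=\mathrm{ord}+x\log$, with $\lambda^1_{q_1}$ independent of $\lambda^0_{q_1}$. Up to a constant, $P_\chi$ becomes
$$(1+\beta_1x_1)(1+\beta x)\pm a(\alpha_\chi)b(u_\chi)\,x_1x .$$
Here $u_\chi\ne0$ is the unit dual to $\lambda^0_{q_1}$. The global class $\alpha_\chi$ has component in $\lambda^1_{q_1}+\mathbf C_p\lambda^0_{q_1}$ at $q_1$ and satisfies the conditions of $\mathcal W$ elsewhere.

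For generic $(a,b)$, the numbers $a(\alpha_\chi)b(u_\chi)$ are nonzero and distinct. A factorization of a multilinear form partitions its variables, and no $q_1$ can be separated from $q$. This gives irreducibility. The same numbers distinguish the $P_\chi$. ∎

The proof also works if the primes must split in extensions of $L$ generated by inertia at primes outside $S\cup Q$. Such extensions are linearly disjoint from those in which we imposed Frobenius conditions.

## 4.2. A permutation

Let $Z^0_\chi$ be the coefficient of the lowest power of $t$ occurring in $Z_\chi(s)$, as the datum varies. It is a nonzero multilinear form for all large $Q$.

Let $L/F$ be abelian, and consider data split in $L$. Proposition 1.2 applies to $L$ and extends by multilinearity to $\ell(s)$. It shows that the leading coefficient for the trivial character of $L$ is proportional to $\prod_\chi P_\chi$. Corollary 3.2 then gives
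$$\prod_\chi Z^0_\chi\ \propto\ \prod_\chi P_\chi .$$
By Lemma 4.2 and unique factorization, $Z^0_\chi\propto P_{\pi(\chi)}$ for a permutation $\pi$ of the characters of $G$.

Since primes can be deleted, $\pi$ and the constants do not depend on $Q$. They do not change when $L$ is enlarged, because the $P_\chi$ remain nonzero and distinct on the smaller supply of data. In particular $\pi$ preserves every finite subgroup of characters. So $\pi(\chi)=\chi^{n(\chi)}$, with $n(\chi)$ invertible modulo the order of $\chi$. It remains to prove $n(\chi)=1$.

## 4.3. Reduction to $K$

Let $F'/F$ be cyclic. Corollary 3.2 expresses $Z^0_{\chi|F'}$, on data from $F$, as the product of the $Z^0_{\chi\chi'}$, with $\chi'$ trivial on $G_{F'}$. The same holds for the $P$'s. Hence $\pi$ commutes with restriction to $F'$.

Suppose $\chi_1,\chi_2$ have order $m$ and generate $(\mathbf Z/m)^2$. On the field cut out by $\chi_1\chi_2^{-1}$ they become equal and keep order $m$, so $n(\chi_1)=n(\chi_2)$. Any two characters of order $m$ are independent of a third. Thus $n(\chi)=n_F(m)$ depends only on $m$, and $n_F=n_{F'}$ for cyclic $F'/F$.

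Now let $\widetilde F/F$ be Galois. By Artin's induction theorem, there is a relation $h\cdot1=\sum h_j\mathrm{Ind}_{F_j}^F1$ with $h>0$ and each $\widetilde F/F_j$ cyclic. Take $\chi$ of order $m$, cutting out a field disjoint from $\widetilde F$, and put $n=n_{\widetilde F}(m)=n_{F_j}(m)$. Corollary 3.2 and Lemma 4.2 give
$$(Z^0_\chi)^h\propto\prod_j(P_{\chi^n|F_j})^{h_j}\propto(P_{\chi^n})^h .$$
So $n_F=n_{\widetilde F}$. Taking $\widetilde F$ Galois over $K$, we obtain $n_F=n_K$.

## 4.4. The case $F=K$

We use Kato's reciprocity law for elliptic units [Ka, Prop. 15.9], in the following form. Let $\psi$ be a critical character of $K$. For each finite abelian extension split above $pc$ and unramified outside $S$, with group $\Delta$, there is a class in $H^1(\mathcal O_{K,S},\varepsilon\psi^{-1}\otimes\mathcal O[\Delta])$ whose local pairing with $\ell$ is
$$\kappa'\sum_\nu L_S((\psi\nu)^{-1},0)e_\nu .$$
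The constant $\kappa'\neq0$ is independent of $S$ and $\Delta$.

Choose $\chi$ of order $m$ with $\chi_v\ne1$ for $v\in S$. The vector $\eta_{Q,\lambda}$ has two coordinates. By Lemmas 2.3(b) and 4.2, we can choose $Q$ so that they are coprime polynomials in $\lambda$ at $\mathbb 1$, and so that $Z^0_\chi\ne0$. They remain coprime at critical points $\psi$ near $\mathbb 1$.

By Lemma 2.1, globalize the $2r$ forms $2\,\mathrm{ord}_q$ and $2\log_q$. In the limit, the elliptic units give a global class $z$ over $\mathcal O[[X_1,\dots,X_{2r}]]$.

Restrict $z$ to the line given by a $\mathbf Z_p$-valued $\lambda$ with $\eta_{Q,\lambda}(\ell)\ne0$. If the restriction is nonzero, write it as $X^jz'$ with $z'(0)\ne0$. The class $z'(0)$ lifts to first order, so it is killed by every $\lambda_q$. It is unramified at the extra primes $q'$, since $\psi(q')\ne1$. Its localization at $p$ is therefore a nonzero multiple of $\eta_{Q,\lambda}$, and pairs nontrivially with $\ell$. By (3.1), $j\ge r$.

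These lines are Zariski dense. So $\mathrm{loc}_pz$ vanishes to order $r$, and its part of degree $r$ is everywhere collinear with $\eta_{Q,\lambda}$. By coprimality, it is a constant multiple of $\eta_{Q,\lambda}$. By (3.1) again, $Z_{Q,\lambda}(\ell)$ is a constant multiple of $\eta_{Q,\lambda}(\ell)$.

Letting the critical point tend to $\mathbb 1$ gives $Z^0_\chi\propto P_\chi$. Hence $n_K(m)=1$, and Proposition 4.1 is proved. ∎

# Chapter 5. Linear relations at supersingular primes

In this chapter $p$ does not split in $K$.

## 5.1. The universal local character

Let $\mathbf T$ be the maximal torsion-free pro-$p$ quotient of $F_p^\times=\prod_{v\mid p}F_v^\times$. Apply Lemma 2.1 to each coordinate. We get characters $\Psi_n:G_F\to\mathbf T/p^n$ whose restriction to $F_p^\times$ is twice the projection. Away from $p$, they are ramified at a set $Q_0$ with one prime for each coordinate, and these inertia groups generate the image.

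Put $R=\Lambda[[\mathbf T]]$ and $\Phi=\chi[\varphi]\Psi$, with ramification set $S\cup Q_0$. We index auxiliary primes by pairs $(n,m)$, and let $m\to\infty$ before $n\to\infty$. We require $q_{n,m}$ to split in the field cut out by $\Psi_n$, and call such data *$\Psi$-split*.

**Proposition 5.1.** *If $\sum a_i\eta_i=0$ on $N(\Phi)$, for finitely many $\Psi$-split data and $a_i\in R$, then $\sum a_iZ_i=0$.*

## 5.2. Density of polar parts

The $p$-divisible group $\mathcal G$ of $A$ is connected. So $M=\prod_{v\mid p}M_v$ is the perfectoid open polydisc of dimension $d$ [SW, Prop. 3.1.3].

Compute $R\Gamma_c(M,\mathscr O^+/p^n)$ from the polyannuli covering the complement of a closed polydisc. It is almost concentrated in degree $d$, where it is almost spanned by the monomials with all exponents negative. It is thus almost isomorphic to $\mathcal H/p^n[-d]$, where $\mathcal H$ is the completed colimit under $[p]^*$ of the local cohomology $H^d_0(\mathcal G,\mathscr O)$.

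Modulo $p^n$, the $\mathcal G[p^m]$ are cofinal among the infinitesimal neighbourhoods of $0$. Hence the polar parts $f/\prod\log_\sigma$, with $f\in C_c^\infty(V_p\mathcal G)$, are dense in $\mathcal H[1/p]$.

Cartier duality identifies the completion of $H^d_0(\mathcal G,\mathscr O)$ with the algebra of functions on the scheme $T_p\mathcal G^\vee$. It sends $f$ to its Fourier transform $\hat f$. It sends $\partial=\prod_\sigma\partial/\partial\log_\sigma$, up to sign, to multiplication by the product $x$ of the Hodge–Tate coordinates.

After inverting $p$, let $\mathcal H^\times$ be the summand supported on the generators of the Tate module. They form a torsor under $T=\prod_{v\mid p}\mathcal O_v^\times$. On them, $x$ is a nonzero constant times $N_{F/K}$. Normalize the constant to be 1. Then a power of $x$ differs from 1 by a topologically nilpotent element. Therefore
$$\partial\text{ is invertible on }\mathcal H^\times,\quad\text{and }\partial^k\to1\text{ as }k\to0\text{ in }\widehat{\mathbf Z}.\tag{5.1}$$

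## 5.3. Proof of Proposition 5.1

Put $y=\sum a_iZ_i$. As $R$ is a domain, we may multiply $y$ by any nonzero element. We arrange in this way that the $a_i$ vanish at every torsion point where $\Phi_v$ is unramified for some $v\mid p$, or trivial for some $v\in S\cup Q_0$.

Write $\mathcal O_{\mathfrak p}\times\mathbf T=T'\times T''$, where $T'$ is the saturation of the image of $T$. The map $T\to T'$ has finite kernel and cokernel. It suffices to prove $y=0$ after specializing $T''$ at an arbitrary character of finite order.

**Step 1: a linear form.** The set $Q_0$ is not empty, so its classes already avoid the origin. The definition of $Z$ thus applies to every class in
$$H^{d+r_p}\big(F_p^\times,R\Gamma_c(M,\mathscr O^+/p^n)\otimes J(\Phi)\big).\tag{5.2}$$
Here $r_p$ is the number of places above $p$, and $J$ is any discrete $R$-module. The construction is natural in $J$. Its values have coefficients in an ultrapower of $\mathcal O_{\mathbf C_p}/p^n$. We multiply once by $p$ to absorb the almost isomorphisms.

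Take $J=C^\infty(T',\mathcal O/p^n)$, into which every ring $(\mathcal O/p^n)[T'/p^m]$ embeds. The higher $T$-cohomology of $\mathcal H\otimes J$ is killed by the order of the torsion of $T$. So, up to a factor independent of $n$, every class in (5.2) is the top-degree cocycle, on a lattice of uniformizers, whose value is the reduction of an element of
$$\mathcal H'=\big(\mathcal H\,\widehat\otimes\,C(T',\mathcal O)(\Phi)\big)^T .$$
Apply $y$ to this cocycle and evaluate at the identity of $T'$. This defines a bounded linear form $g$ on $\mathcal H'$, invariant under the uniformizers. It suffices to show that a nonzero element of $R$, independent of the specialization, kills $g$.

**Step 2: eigenvectors.** Let $\nu$ be a torsion point extending the chosen character of $T''$. Let $h\in\mathcal H^\times$ be a $T$-eigenvector whose character is inverse to $\Phi_\nu|_T$. It has the form $h=\partial^{-1}h_1$, with $\hat h_1$ a locally constant character. Together with the corresponding eigenfunction on $T'$ it gives an element of $\mathcal H'[1/p]$, on which $g$ takes the value $\sum a_i(\nu)Z_i(h)$. We claim that this value is zero.

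We may assume that $\nu$ is not one of the exceptional points above. Then $\hat h_1$ is ramified at each $v\mid p$. Its inverse Fourier transform is therefore a Gauss sum times a character supported on one orbit of $T$.

Let $k\to0$ in $\widehat{\mathbf Z}$, with $k\ge3$. Let $s_k\to\mathbb 1$ be the corresponding points of weight $k$. Then $\partial^kh$ is a multiple of the polar part of §3.1 for the character $\Phi_\nu\cdot(s_k\circ\varphi)$.

Fix the outer index $n$, so that $\Phi_\nu$ is an actual character of finite order. By (3.1), the vector $(Z_i(\partial^kh))_i$ is proportional to $(Z_i(\ell(s_k)))_i$. By (5.1) it converges to $(Z_i(h))_i$.

Adjoin a datum with $\eta(\ell(\mathbb 1))\ne0$ in the outer limit, using Lemma 2.3(a). Proposition 4.1 shows that $(Z_i(h))_i$ is a multiple of $(\eta_i(\ell(\mathbb 1)))_i$. The vanishing of $2\times2$ minors passes to the limit in $n$. Since $\sum a_i\eta_i=0$, the claim follows.

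**Step 3: conclusion.** By (5.1), these eigenvectors span a dense subspace of the part of $\mathcal H'[1/p]$ with values in $\mathcal H^\times$. Translating by uniformizers, $g$ kills every element whose values are polar parts with $\hat f$ supported in $F_p^\times$.

Choose $\gamma_v\in\mathcal O_v^\times$ of infinite order. The product over $v\mid p$ of the operators (translation by $\gamma_v$) $-\,1$ moves the support of any $\hat f\in C_c^\infty(F_p)$ into $F_p^\times$. On $\mathcal H'$ this product acts, up to a unit, as $\prod_v(\Phi_v(\gamma_v)-b_v)$ for suitable constants $b_v$. This is a nonzero element of $R$. It kills $g$, because polar parts are dense. Hence $y=0$. ∎

## 5.4. An endomorphism

**Proposition 5.2.** *(a) There is an endomorphism $U_\chi$ of $N(\chi[\varphi])\otimes\mathrm{Frac}\,\Lambda$ such that $Z_{Q,\lambda}=\eta_{Q,\lambda}\circ U_\chi$ for all $\Psi$-split data.*

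*(b) Let $\chi=1$ and $S=\{v\mid p\}$, and let $I$ be the augmentation ideal of $\Lambda[1/p]$. Then $U_1$ comes from an endomorphism of $N([\varphi])_I$ that is congruent modulo $I$ to a nonzero scalar.*

*Proof.* (a) The residue field at $\mathfrak q=\ker(R\to\Lambda)$ is regular. By Lemma 2.3(b), the $\eta$'s generate $N(\Phi)_{\mathfrak q}^*$. By Proposition 5.1, the rule $\eta\mapsto Z$ is a well-defined endomorphism of this free module. Transpose it and specialize to $\Lambda$. Both $Z$ and $\eta$ acquire the nonzero factor $\prod_{q\in Q_0}(1-[\varphi](q)^{-1})$, which we cancel.

(b) Localize at the augmentation ideal $\mathfrak n$ of $R[1/p]$. Put $n_v=[F_v:\mathbf Q_p]$. Then
$$H^1(F_v,\Phi)=R_{\mathfrak n}^{n_v+1}/R_{\mathfrak n}E_v,$$
where the coordinates of all the vectors $E_v$ form part of a regular system of parameters. So $N=N(\Phi)_{\mathfrak n}$ has a minimal free resolution by the tensor product of the truncated Koszul complexes
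$$\textstyle\bigwedge^0\xrightarrow{E_v\wedge}\bigwedge^1\to\dots\to\bigwedge^{e_v}.$$
As $n_v+1\ge e_v+2$, the module $N$ is reflexive.

Every prime of height one in $R_{\mathfrak n}$ has regular residue field. Indeed the condition $\Phi_v=1$ has codimension at least two. This is clear for $v\mid p$. For $q\in Q_0$, inertia gives a coordinate of $\mathbf T$ and Frobenius gives an independent equation, since $\varphi(q)\neq0$.

By Lemma 2.3(b), the $\eta$'s therefore generate $N^*$ in codimension one. By reflexivity, $\eta\mapsto Z$ extends to $N^*$, and transposes to an endomorphism $U$ of $N$.

Lift $U$ to the resolution, and let $\overline U$ be the reduction of the lift modulo $\mathfrak n$. Comparing linear terms shows that $\overline U$ commutes with wedging by every vector. The truncated exterior algebra is generated by $\bigwedge^0$ under these operators. So $\overline U$ is a scalar.

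Specialize to $\Lambda$ and cancel the factors at $Q_0$. At $I$, the group $H^2$ of the complex defining $\eta$ has dimension at least $|S|-1$, as the local invariants show. So $\eta$ takes values in $I^{|S|-1}$. If the scalar were zero, every $Z_{Q,\lambda}$ would take values in $I^{|S|}$. This contradicts Proposition 1.2, because Lemma 4.2 and the remark after it give $\Psi$-split data with $P_1\ne0$. ∎

# Chapter 6. Proof of the main theorems

## 6.1. Proof of Theorem 2.6

Suppose first that $p$ splits. Then $N(\chi[\varphi])$ has rank one, and the assertion is an identity in $\Lambda$. By Proposition 4.1, it holds at the torsion points outside a proper closed subset. These points are Zariski dense.

Now let $p$ be non-split. By Proposition 5.2(a), it suffices to show that $U_\chi\ell$ is collinear with $\ell$ over $\mathbb F$. Suppose it is not.

Invert $p$ and a nonzero element of $\Lambda$, so that $N(\chi[\varphi])$ becomes free and is preserved by $U_\chi$. Scale $\ell$ so that one coordinate is 1. Adjoin to this ring the coordinates of $\ell$ and the inverse of a nonzero coordinate of $U_\chi\ell\wedge\ell$. We obtain a subring $\mathcal A\subset\mathbb F$ of finite type over $\Lambda$.

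By Chevalley's theorem, the image of $\mathrm{Spec}\,\mathcal A$ contains a nonempty open set of $\mathrm{Spec}\,\Lambda[1/p]$, hence a torsion point $\theta$. Choose a valuation ring $B\supset\mathcal A$ of $\mathbb F$ centred at $\theta$. Translate $\mathfrak X$ by $\theta$ and replace $\chi$ by $\chi\cdot(\theta\circ\varphi)$. Then $B$ is centred at $I$, and
$$U_\chi\ell\wedge\ell\ \text{ is integral over }B\text{ and nonzero modulo }\mathfrak m_B.\tag{6.1}$$

Let $L$ be the field cut out by $\chi$, and let $\chi'$ run through the characters of $\mathrm{Gal}(L/F)$. Use data split in $L$ and in the fields cut out by the characters $\Psi$ of $F$ and of $L$, with their conjugates. Shapiro's lemma gives
$$H^1(L_p,[\varphi])=\bigoplus_{\chi'}H^1(F_p,\chi'[\varphi]).$$
Let $\mathrm{pr}$ be the projection from the $[L:K]$-th exterior power onto $\bigotimes_{\chi'}\bigwedge^d$. Up to a factor independent of the datum, $\eta^L=\big(\bigotimes_{\chi'}\eta^{\chi'}\big)\circ\mathrm{pr}$.

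Combine Corollary 3.2 with Proposition 5.2(a), for $L$ and for each $\chi'$. By Lemma 2.3(b), the resulting scalar identities give an identity of vectors:
$$\mathrm{pr}(U^L_1\ell_L)=\kappa\bigotimes_{\chi'}U_{\chi'}\ell_{\chi'},\qquad\kappa\in\mathbb F^\times .$$

Tensor the local cohomology modules with $B$ and divide by torsion. They become free. Scale each $\ell_{\chi'}$ to be primitive. Then $\ell_L=\bigwedge\ell_{\chi'}$ is primitive too.

By Proposition 5.2(b), the left side is congruent modulo $\mathfrak m_B$ to a nonzero multiple of $\bigotimes\ell_{\chi'}$. A nonzero pure tensor determines its factors up to scalars. So the primitive multiple of $U_\chi\ell$ is collinear with $\ell$ modulo $\mathfrak m_B$. Since $U_\chi\ell$ is itself integral, this contradicts (6.1). ∎

## 6.2. Proof of Theorem B

Write $\psi=\chi\cdot(s\circ\varphi)$. The point $s$ is regular, because $\psi$ has weight different from 0 and 2. By Theorem 2.5, $Z_\emptyset(\ell)\ne0$.

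By Lemma 2.3(a), some datum allowed in Theorem 2.6 has $\eta_{Q,\lambda}(\ell)\ne0$. That theorem then gives $\eta_\emptyset(\ell)\ne0$. So $H^1_f(F,\psi\otimes\mathbf Q_p)=0$, and $H^1_f(F,\psi\otimes\mathbf Q_p/\mathbf Z_p)$ is finite.

Now let $p$ be so large that Corollary 3.3 applies. We may also assume that $1,\psi,\varepsilon\psi^{-1}$ are distinct modulo the maximal ideal of $\mathcal O$, and that $\psi(v)\not\equiv Nv$ for $v\mid c$.

Form the matrix $\mathsf M$ of the empty datum over $\mathcal O$, using integral classes that form a basis of $H^1_f(F_p,\psi)$ modulo torsion. Its cokernel $\mathsf C$ is finite. By Poitou–Tate duality, the dual of $\mathsf C$ maps to $H^1(F,\psi\otimes\mathbf Q_p/\mathbf Z_p)$, and the image contains the Selmer group. The map $\mathsf M^{-1}$ identifies $\mathsf C$ with a submodule of $H^1(F,\varepsilon\psi^{-1}\otimes\mathbf Q_p/\mathbf Z_p)$.

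Add one auxiliary prime $q$ with $\lambda_q=\log_q$. By (2.1) and Theorem 2.6,
$$\mathsf s-b\,\mathsf M^{-1}a=\pm\frac{\eta_{q,\log}(\ell)}{\eta_\emptyset(\ell)}=\pm\frac{Z_{q,\log}(\ell)}{Z_\emptyset(\ell)} .$$
The right side is integral by Corollary 3.3. Hence $b\,\mathsf M^{-1}a\in\mathcal O$ for every $q$.

As $q$ varies, the pairs $(a,b)\in\mathsf C\times\mathsf C^\vee$ form an additive group. The three residual characters are distinct, so the proof of Lemma 2.2 applies integrally. The $\mathcal O$-span of this group is $\mathsf C_0\times\mathsf C^\vee$, where $\mathsf C_0$ is the span of the $a$'s. Moreover no nonzero Selmer class vanishes on all of $\mathsf C_0$.

The quadratic form $b\,\mathsf M^{-1}a \bmod\mathcal O$ vanishes on the group. Its polar form is $\mathcal O$-bilinear, so it vanishes on the span. Thus $\mathsf C_0$ is orthogonal to all of $\mathsf C^\vee$, and $\mathsf C_0=0$. The Selmer group is therefore zero. ∎

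## 6.3. Proof of Theorem A

Let $K$ be the CM field. If $K\not\subset F$, then $L(E/FK,s)=L(E/F,s)^2$, and the map $Ш(E/F)\to Ш(E/FK)$ has finite kernel. So we may assume $K\subset F$.

By Deuring, $E$ has a Hecke character $\psi$ of weight one, and
$$L(E/F,1)=|L(\bar\psi,1)|^2=|L(\psi^{-1},0)|^2 .$$
The representation $V_pE\otimes\overline{\mathbf Q}_p$ is the sum of the two $p$-adic characters attached to $\psi$. For almost all $p$ the decomposition holds integrally. The Bloch–Kato local conditions are the Kummer conditions [BK, §3].

By Theorem B, $\mathrm{Sel}_{p^\infty}(E/F)$ is finite for every $p$ and zero for almost all $p$. Hence $E(F)$ and $Ш(E/F)$ are finite. ∎
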